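\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\Eff{\overline{\mathrm{Eff}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}

\newenvironment{claimproof}{\par\noindent{\it Proof.}}{\hfill$\blacksquare$\par\medskip}

\title[Int-amplified endomorphisms in positive characteristic]
{Global $F$-regularity and Frobenius liftings of varieties admitting an int-amplified endomorphism}
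\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $p>0$ with an int-amplified endomorphism of degree prime to $p$.
We prove that if $X$ is rationally chain connected, or has finite \'etale fundamental group, or satisfies $\chi(X,\cO_X)\neq 0$, then $X$ is globally $F$-regular, hence of Fano type, and $X$ lifts modulo $p^2$ together with its Frobenius morphism.
The dimension and the prime $p$ are arbitrary, and the minimal model program is not used.
It follows that the conjecture of Achinger, Witaszek and Zdanowicz on Frobenius liftings implies that these varieties are toric.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$.
A surjective endomorphism $f\colon X\to X$ is called \emph{int-amplified} if $f^*H-H$ is ample for some ample divisor $H$.
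The basic examples are the multiplication maps of abelian varieties and of toric varieties.
In characteristic zero, one expects that the toric varieties are the only rationally connected $X$ with such an endomorphism.
This is a theorem of Nakayama \cite{Nak02} for surfaces, and Fakhruddin \cite[Question 4.4]{Fak03} asked it in general for polarized endomorphisms.
In arbitrary dimension, Yoshikawa obtained the following result.

\begin{thm}[{\cite[Corollary 1.4]{Yos21}}]\label{thm:yoshikawa}
Suppose that $k$ has characteristic zero.
If $X$ is rationally connected and has an int-amplified endomorphism, then $X$ is of Fano type.
\end{thm}

In characteristic $p>0$, a power of Frobenius is an int-amplified endomorphism of any projective variety defined over a finite field.
It is therefore natural to require that $\deg f$ be prime to $p$.
This leads to the question studied here.

\begin{question}[cf.~{\cite[Question 1.2]{Yos21}}]\label{question}
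Suppose that $k$ has characteristic $p>0$, and that $X$ is rationally chain connected and has an int-amplified endomorphism of degree prime to $p$.
Is $X$ of Fano type? Is $X$ toric?
\end{question}

The proof of Theorem \ref{thm:yoshikawa} depends on the equivariant minimal model program of Meng and Zhang \cite{MZ18, Men20} and on the canonical bundle formula.
Cascini, Meng and Zhang \cite{CMZ20} developed the equivariant minimal model program for threefolds with $p>5$.
Kawakami and Totaro \cite{KT25} proved Bott vanishing for varieties with an endomorphism as in Question \ref{question}.
They also proved that such a variety is globally $F$-regular if it is Fano, which is the earlier result closest to ours.

Recall that $X$ is \emph{globally $F$-regular} if, for every effective divisor $D$, the map $\cO_X\to F^e_*\cO_X(D)$ splits for some $e>0$.
Schwede and Smith \cite{SS10} showed that a globally $F$-regular variety is of \emph{Fano type}: there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample.
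Our first theorem makes no positivity assumption on $-K_X$.

\begin{thm}[Theorem \ref{thm:regular'}]\label{thm:regular}
Suppose that $k$ has characteristic $p>0$ and that $X$ has an int-amplified endomorphism $f$ of degree prime to $p$.
Then the following are equivalent.
\begin{enumerate}
\item $X$ is globally $F$-regular.
\item The \'etale fundamental group $\pi_1(X)$ is finite.
\item $f$ induces a surjection on \'etale fundamental groups.
\item $\chi(X,\cO_X)\neq 0$.
\end{enumerate}
\end{thm}

This answers the first half of Question \ref{question} in every dimension and for every $p$.

\begin{cor}[Corollary \ref{cor:rcc'}]\label{cor:rcc}
In the situation of Question \ref{question}, $X$ is of Fano type.
\end{cor}

We turn to the second half.
We say that $X$ is \emph{$F$-liftable} if it lifts to the ring $W_2(k)$ of Witt vectors of length two together with its Frobenius morphism.
Toric varieties are $F$-liftable, and the property is very restrictive.
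For example, it fails for smooth quadrics of dimension at least three and for the quintic del Pezzo surface \cite{AWZ21, AWZ23}.
The converse statement is conjectured.

\begin{conj}[Achinger--Witaszek--Zdanowicz \cite{AWZ21}, simply connected case]\label{conj:awz}
A simply connected $F$-liftable smooth projective variety is toric.
\end{conj}

Frobenius liftings and int-amplified endomorphisms are known to have similar consequences, such as Bott vanishing.
Our second theorem produces the former from the latter.

\begin{thm}[Theorem \ref{thm:lift'}]\label{thm:lift}
If the equivalent conditions of Theorem \ref{thm:regular} hold, then $X$ is simply connected and $F$-liftable.
\end{thm}

Thus Conjecture \ref{conj:awz} implies a positive answer to the second half of Question \ref{question}, and also to Fakhruddin's question in characteristic zero (Corollary \ref{cor:toric}).
We do not prove unconditionally that $X$ is toric.
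Nor do we treat singular varieties or the structure of the Albanese morphism, both of which are covered by \cite{Yos21} in characteristic zero.

Here is an outline of the proofs.
The geometric input is the following theorem, which needs only separability.

\begin{thm}[Theorem \ref{thm:cone}, Corollary \ref{cor:big}]\label{thm:ram}
Let $f$ be a separable int-amplified endomorphism of $X$ which is surjective on \'etale fundamental groups.
Then the pseudo-effective cone of $X$ is the closed convex cone generated by the components of the ramification divisors $R_{f^m}$ for $m\geq1$.
Some $R_{f^m}$ supports an effective ample divisor, and $-K_X$ is big.
\end{thm}

To prove it, we take a line bundle $L$ and consider the subsheaf of $f^j_*L$ generated by global sections.
Its rank is $h^0(X,L)$ for $j\gg0$.
The assumption on $\pi_1(X)$ means that the sheets of $f$ are connected to each other through the ramification, and this bounds the growth of the rank from $j$ to $j+1$.
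We deduce that $h^0(X,L)$ is bounded in terms of the degree of $L$ on any movable curve class which meets the iterated preimages of $R_f$ sufficiently positively (Proposition \ref{prop:growth}).
A theorem of Cascini, Hacon, Musta\c{t}\u{a} and Schwede then shows that such a class is positive on every non-zero pseudo-effective class.

Next, let $u_0,\dots,u_N$ be sections of a line bundle $A$ with no common zero.
Using Theorem \ref{thm:ram} and test ideals, we show that the Jacobian of some iterate $f^m$ lies in the ideal generated by the $u_i$.
Equivalently, the trace map decomposes as
\[
f^m_*\cO_X\xrightarrow{\ (u_i)\ } (f^m_*A)^{\oplus (N+1)}\longrightarrow \cO_X
\]
(Theorem \ref{thm:trace}).
The obstructions to global $F$-regularity and to $F$-liftability disappear after a sufficiently ample twist.
When $\deg f$ is prime to $p$, this decomposition allows us to remove the twist.
The idea of combining the trace on differential forms with Serre vanishing comes from \cite{KT25}.

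\vspace{15pt}
{\bf Notation and Terminology.}
Except in Corollary \ref{cor:toric}, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$, and $X$ is a smooth projective variety of dimension $n\geq1$.
\begin{itemize}
\item $F$ is the absolute Frobenius morphism, and $K(X)$ is the function field of $X$.
\item $N^1(X)$ is the real N\'eron--Severi space, and $\Eff(X)\subset N^1(X)$ is the pseudo-effective cone. A divisor or line bundle and its class are denoted by the same letter.
\item For a finite separable surjective morphism $g$ of smooth varieties, $R_g$ is the divisor of the Jacobian determinant of $g$.
\item An endomorphism is \emph{$\pi_1$-surjective} if it induces a surjection on \'etale fundamental groups. This means that it does not factor through a connected finite \'etale cover of its target of degree greater than one.
\end{itemize}

\section{Preliminaries}

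\subsection{Globally $F$-regular and $F$-liftable varieties}

\begin{prop}\label{prop:gfr}
If $X$ is globally $F$-regular, then $X$ is of Fano type, $\chi(X,\cO_X)=1$, and $\pi_1(X)$ is trivial.
\end{prop}

\begin{proof}
The first assertion is \cite[Theorem 1.1]{SS10}.
The second holds because $H^i(X,\cO_X)=0$ for $i>0$ by \cite{Smi00}.
A smooth projective variety is globally $F$-regular as soon as the required splitting exists for one effective ample divisor \cite{Smi00, SS10}.
Such a splitting pulls back to any connected finite \'etale cover $Y\to X$.
Hence $1=\chi(Y,\cO_Y)=\deg(Y/X)\,\chi(X,\cO_X)=\deg(Y/X)$.
\end{proof}

Let $B^1_X\subset Z^1_X\subset F_*\Omega^1_X$ be the $\cO_X$-submodules of locally exact forms and of closed forms.
We have exact sequences of locally free sheaves
\begin{gather}
0\to\cO_X\to F_*\cO_X\xrightarrow{\ \mathrm{d}\ } B^1_X\to0,\label{eq:frob}\\
0\to B^1_X\to Z^1_X\xrightarrow{\ C\ }\Omega^1_X\to0,\label{eq:cartier}
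\end{gather}
where $C$ is the Cartier operator.

\begin{thm}[{\cite[Appendix]{MS87}, \cite{Sri90}; see also \cite[\S3]{AWZ21}}]\label{thm:ms}
$X$ is $F$-liftable if and only if \eqref{eq:cartier} splits.
\end{thm}

Let $g\colon X\to X$ be a finite separable surjective morphism.
For a line bundle $A$, duality gives an isomorphism
\begin{equation}\label{eq:duality}
\Hom(g_*A,\cO_X)\simeq H^0(X,\cO_X(R_g)\otimes A^{-1}),
\end{equation}
which is functorial in $A$.
For $A=\cO_X$, the trace map $\Tr_g\colon g_*\cO_X\to\cO_X$ corresponds to a section $J_g$ with divisor $R_g$ (see \cite[\S4]{ST14}).

\begin{lem}[cf.~\cite{KT25}]\label{lem:forms}
There is an $\cO_X$-linear map $\Tr_g\colon g_*\Omega^1_X\to\Omega^1_X$ with $\Tr_g(g^*\alpha)=(\deg g)\alpha$.
The trace maps commute with $\mathrm{d}$, preserve closed forms, and commute with $C$.
In particular, they define a morphism from the direct image of \eqref{eq:cartier} under $g$ to \eqref{eq:cartier}.
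\end{lem}

\begin{proof}
Over the dense open set where $g$ is \'etale, the trace of a form is defined by summing over the sheets, and all the compatibilities are clear.
So we only have to check that $\Tr_g(\alpha)$ is regular for each local section $\alpha$ of $g_*\Omega^1_X$.
For every local section $\beta$ of $\Omega_X^{n-1}$, the form $\Tr_g(\alpha)\wedge\beta=\Tr_g(\alpha\wedge g^*\beta)$ is regular, since the trace on top forms is the duality map $g_*\omega_X\to\omega_X$.
The wedge pairing is perfect, so $\Tr_g(\alpha)$ is regular.
\end{proof}

\subsection{Int-amplified endomorphisms}
Let $f$ be an int-amplified endomorphism of $X$ of degree $d$.
It is finite, and $f^*$ is an automorphism of $N^1(X)$ with inverse
\[
P:=d^{-1}f_*.
\]
Both $f^*$ and $P$ preserve $\Eff(X)$.
We fix a very ample divisor $H$ and a real number $\theta>1$ such that $f^*H-\theta H$ is ample.
Note that $d=(f^*H)^n/H^n>1$.
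We use the norm
\[
\|x\|:=\inf\{t\geq0\mid tH+x\text{ and }tH-x\text{ are nef}\}
\]
on $N^1(X)$.
If $\|x\|<t$, then $tH+x$ is ample.

\begin{lem}\label{lem:linear}
Let $x\in N^1(X)$ be non-zero, and put $x_j=(f^j)^*x$.
\begin{enumerate}
\item We have $\|f^*x\|\geq\theta\|x\|$.
\item Let $w$ be a limit point of the sequence $x_j/\|x_j\|$, and let $\epsilon>0$.
Then there is a constant $C_0$ such that, for every sufficiently large $M$, some $j$ satisfies
\[
M\leq\|x_j\|\leq C_0M\qquad\text{and}\qquad \Bigl\|\frac{x_j}{\|x_j\|}-w\Bigr\|<\epsilon .
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $tH\pm f^*x$ are nef, then $f^*(t\theta^{-1}H\pm x)$ are nef, and so are $t\theta^{-1}H\pm x$.
This proves (1).

By the Jordan normal form, we can write
\[
x_j=j^s\rho^j\bigl(\zeta_1^jy_1+\dots+\zeta_r^jy_r+o(1)\bigr),
\]
where $\rho>0$, $|\zeta_i|=1$, and $y_1,\dots,y_r$ are linearly independent complex vectors with $r\geq1$.
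Let $T$ be the closure of the set of positive powers of $\zeta=(\zeta_1,\dots,\zeta_r)$.
It is a compact group, and $\Phi(z)=\sum z_iy_i$ is real and nowhere zero on $T$.
We have $w=\Phi(z)/\|\Phi(z)\|$ for some $z\in T$.
For any neighborhood $U$ of $z$, finitely many of the translates $\zeta^{-i}U$ with $i\geq0$ cover $T$.
Hence the set of $j$ satisfying the second condition of (2) is infinite, and its gaps are bounded by some integer $l$.
For large $M$, the least element $j$ of this set with $\|x_j\|\geq M$ satisfies $\|x_j\|\leq\|f^*\|^lM$.
\end{proof}

If $f$ is separable, then the chain rule gives
\begin{equation}\label{eq:chain}
R_{f^m}=\sum_{j=0}^{m-1}(f^j)^*R_f .
\end{equation}
If $f$ is also $\pi_1$-surjective, then $f$ is not \'etale, so $R_f\neq0$.

\subsection{Pseudo-effective divisors and test ideals}
For a pseudo-effective $\R$-divisor $D$, let $N_\sigma(D)$ be the negative part of its divisorial Zariski decomposition.
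It is an effective $\R$-divisor, and $N_\sigma(D)\leq D'$ for every effective $\R$-divisor $D'\equiv D$.

\begin{thm}[{\cite[Theorem 1.1]{CHMS14}}]\label{thm:chms}
Let $D$ be a pseudo-effective $\R$-divisor on $X$ with $D\not\equiv N_\sigma(D)$.
Then there is an ample divisor $A$ such that $h^0(X,\cO_X(\lfloor mD\rfloor+A))$ is unbounded as $m\to\infty$.
\end{thm}

\begin{thm}[{\cite[\S3, \S4]{Mus13}}]\label{thm:mustata}
Let $D$ be a big divisor on $X$, and let $\mathfrak b$ be its asymptotic test ideal with exponent one.
\begin{enumerate}
\item The sheaf $\mathfrak b\otimes\cO_X(D+K_X+(n+1)H)$ is globally generated.
\item For every $l\geq1$, the base ideal of $|lD|$ is contained in $\mathfrak b^l$.
\end{enumerate}
\end{thm}

Assertion (2) combines subadditivity with the fact that the base ideal of $|lD|$ lies in the asymptotic test ideal of $lD$.

\section{Direct images under the iterates}

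In this section, we bound the number of sections of a line bundle by following its direct images under $f^j$.

\begin{prop}\label{prop:growth}
Let $f$ be a separable $\pi_1$-surjective int-amplified endomorphism of $X$.
Let $c\colon N^1(X)\to\R$ be a linear function which is non-negative on $\Eff(X)$, and put
\[
m_j:=\min\{c((f^j)^*D)\mid D\text{ is a prime component of }R_f\}.
\]
Assume that, for some $j_0$, we have $m_j>0$ for all $j\geq j_0$ and $\sum_{j\geq j_0}m_j^{-1}<\infty$.
Then, for every $b>0$, the numbers $h^0(X,L)$ are bounded as $L$ runs through the line bundles with $c(L)\leq b$.
\end{prop}

\begin{proof}
We may assume that $V:=H^0(X,L)$ is non-zero.
Let $\cG_j$ be the image of the evaluation map $V\otimes\cO_X\to f^j_*L$, so that we have an exact sequence
\[
0\to\cK_j\to V\otimes\cO_X\to\cG_j\to0.
\]
The sheaf $\cG_j$ is torsion-free.
Let $r_j$ be its rank, and put $c_j:=c\circ(f^j)^*$.
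We have $r_j\leq d^j$.

\begin{claim}\label{claim:limit}
We have $r_j=\dim V$ for $j\gg0$.
\end{claim}

\begin{claimproof}
Put $K=K(X)$ and $K_j=(f^j)^*K\subset K$.
The polar divisor of a non-constant element of $K_j$ is the pullback of a non-zero effective divisor by $f^j$.
The norms of non-zero effective divisors are bounded away from zero, so Lemma \ref{lem:linear}(1) gives $\bigcap_jK_j=k$.

We regard $V$ as a subspace of $K$.
Then $r_j$ is the dimension of the $K_j$-span of $V$.
Let $Q_j\subset V\otimes_kK$ be the $K$-span of the kernel of the multiplication map $V\otimes_kK_j\to K$.
The spaces $Q_j$ decrease, so they are equal to a fixed space $Q$ for $j\gg0$.
Since $Q$ is defined over every $K_j$, its basis in reduced echelon form has entries in $k$.
Thus $Q$ is spanned by elements $v\otimes1$ with $v\in V$.
The multiplication map $V\otimes_kK\to K$ vanishes on $Q$, and hence $Q=0$.
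\end{claimproof}

\begin{claim}\label{claim:degree}
We have $c_j(\det\cG_j)\leq r_jb$.
\end{claim}

\begin{claimproof}
Let $h\colon Y\to X$ be the normal Galois closure of $f^j$, and let $\rho_a\colon Y\to X$, for $1\leq a\leq d^j$, be the morphisms with $f^j\circ\rho_a=h$.
The natural map $h^*f^j_*L\to\bigoplus_a\rho_a^*L$ is generically an isomorphism, because $f$ is separable.
Taking $r_j$-th exterior powers over the locus where $\cG_j$ is locally free, we find a set $I$ of $r_j$ indices and a non-zero map
\[
h^*\det\cG_j\to\bigotimes_{a\in I}\rho_a^*L.
\]
Since $h_*\rho_a^*L=(\deg h)P^jL$, the class $r_jP^jL-\det\cG_j$ is pseudo-effective.
We apply $c_j$ and use $c_j(P^jL)=c(L)\leq b$.
\end{claimproof}

From now on, let $h\colon Y\to X$ be the normal Galois closure of $f$ itself.
Let $G$ be its Galois group, and let $\rho_1,\dots,\rho_d\colon Y\to X$ be the morphisms with $f\circ\rho_a=h$.
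The group $G$ permutes them transitively.
We say that two distinct indices $a,a'$ are \emph{adjacent} if $\rho_{a'}=\rho_a\circ\sigma$ for an element $\sigma$ of the inertia group of some prime divisor on $Y$.

\begin{claim}\label{claim:connected}
Any two indices are joined by a chain of adjacent indices.
\end{claim}

\begin{claimproof}
Let $G_0$ be the normal subgroup generated by the inertia groups of all prime divisors on $Y$, and let $G_1$ be the stabilizer of $\rho_1$.
Then $f$ factors through $Y/(G_0G_1)\to X$.
This morphism is \'etale in codimension one, hence \'etale by purity of the branch locus.
Since $f$ is $\pi_1$-surjective, we have $G_0G_1=G$.
Thus $G_0$ acts transitively on the indices.
\end{claimproof}

Fix $j\geq j_0$, and let $U_a\subset V\otimes_kK(Y)$ be the generic fiber of $\rho_a^*\cK_j$.
It has codimension $r_j$.
The sheaf $\cK_{j+1}$ is the kernel of $V\otimes\cO_X\to f_*\cG_j$, and $h^*f_*\cG_j$ agrees generically with $\bigoplus_a\rho_a^*\cG_j$.
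Therefore $U_1\cap\dots\cap U_d$ has codimension $r_{j+1}$.

\begin{claim}\label{claim:adjacent}
If $a$ and $a'$ are adjacent, then
\[
t:=\dim U_a/(U_a\cap U_{a'})\leq\frac{2|G|b}{m_j}\,r_j.
\]
\end{claim}

\begin{claimproof}
Write $\rho_{a'}=\rho_a\circ\sigma$, where $\sigma$ lies in the inertia group of a prime divisor $E\subset Y$.
Then $\rho_a|_E=\rho_{a'}|_E$.
We work on a smooth open subset of $Y$, with complement of codimension at least two, which both $\rho_a$ and $\rho_{a'}$ send into the locus where $\cG_j$ is locally free.
The composite
\[
\alpha\colon\rho_a^*\cK_j\to V\otimes\cO_Y\to\rho_{a'}^*\cG_j
\]
has generic rank $t$, and its restriction to $E$ is zero.
Let $\mathcal I$ be its image.

The kernel of $\alpha$ is a subsheaf of a trivial bundle, so $-c_1(\ker\alpha)$ is an effective class.
Since $c_1(\cK_j)=-c_1(\cG_j)$, this means that
\[
c_1(\mathcal I)+\rho_a^*c_1(\cG_j)
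\]
is effective.
On the other hand, $\mathcal I(E)$ is a subsheaf of $\rho_{a'}^*\cG_j$, and the quotient is globally generated.
Hence
\[
\rho_{a'}^*c_1(\cG_j)-c_1(\mathcal I)-tE
\]
is effective.
We add these two classes of Weil divisors on $Y$ and push forward by $h$.
Putting $B=h(E)$, we find that $2|G|\,P(\det\cG_j)-tB$ is pseudo-effective.
Applying $c_{j+1}$ and Claim \ref{claim:degree}, we obtain
\[
t\,c_j(f^*B)\leq2|G|\,c_j(\det\cG_j)\leq2|G|br_j.
\]
Since $\sigma\neq1$, the morphism $h$ is not \'etale over the generic point of $B$, and so neither is $f$.
Thus $f^*B$ contains a component of $R_f$, and $c_j(f^*B)\geq m_j$.
\end{claimproof}

By Claim \ref{claim:connected}, we can order the indices so that each one after the first is adjacent to an earlier one.
Intersecting the spaces $U_a$ in this order and using Claim \ref{claim:adjacent}, we get
\[
r_{j+1}\leq r_j\Bigl(1+\frac{2(d-1)|G|b}{m_j}\Bigr).
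\]
By Claim \ref{claim:limit}, it follows that
\[
h^0(X,L)\leq d^{j_0}\prod_{j\geq j_0}\Bigl(1+\frac{2(d-1)|G|b}{m_j}\Bigr).
\]
The product converges and does not depend on $L$.
\end{proof}

\section{Ramification divisors and the pseudo-effective cone}

In this section, we prove Theorem \ref{thm:ram} together with a quantitative refinement.
Throughout the section, $f$ is a separable $\pi_1$-surjective int-amplified endomorphism of $X$.

\begin{defn}
A \emph{limit ramification class} is a limit point of the sequence
\[
(f^j)^*D/\|(f^j)^*D\|\qquad(j\to\infty)
\]
for some prime component $D$ of $R_f$.
We denote the set of these classes by $\Lambda$.
\end{defn}

The set $\Lambda$ is a non-empty compact subset of $\Eff(X)\setminus\{0\}$.

\begin{lem}\label{lem:rigid}
Let $\Gamma$ be a prime divisor which is the only effective $\R$-divisor in its numerical class.
Then $\Gamma/\|\Gamma\|\in\Lambda$.
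\end{lem}

\begin{proof}
Put $\Gamma_j=f^j(\Gamma)$.
The divisor $d^{-j}(f^j)^*f^j_*\Gamma$ is effective and numerically equivalent to $\Gamma$, so it equals $\Gamma$.
Hence $f^{-j}(\Gamma_j)=\Gamma$ for all $j$.
Since $f$ is surjective, this gives $f^{-1}(\Gamma_{j+1})=\Gamma_j$.
Write $f^*\Gamma_{j+1}=e_j\Gamma_j$.
By Lemma \ref{lem:linear}(1),
\[
e_0\cdots e_{j-1}\|\Gamma\|=\|(f^j)^*\Gamma_j\|\geq\theta^j\|\Gamma_j\|\longrightarrow\infty.
\]
So $e_j>1$ for infinitely many $j$, and for these $j$ the divisor $\Gamma_j$ is a component of $R_f$.
Thus some component $D$ of $R_f$ equals $\Gamma_j$ for infinitely many $j$.
For each such $j$, the divisor $(f^j)^*D$ is a positive multiple of $\Gamma$.
\end{proof}

\begin{lem}\label{lem:positive}
Let $c\colon N^1(X)\to\R$ be a linear function which is non-negative on $\Eff(X)$ and positive on $\Lambda$.
Then $c$ is positive on $\Eff(X)\setminus\{0\}$.
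\end{lem}

\begin{proof}
By compactness, there is $\delta>0$ such that
\[
c((f^j)^*D)\geq\delta\|(f^j)^*D\|\geq\delta\theta^j\|D\|
\]
for every component $D$ of $R_f$ and all $j\gg0$.
So Proposition \ref{prop:growth} applies to $c$.

Let $E$ be a pseudo-effective $\R$-divisor with $c(E)=0$.
For every divisor $A$ and every $m>0$, we have $c(\lfloor mE\rfloor+A)\leq c(A)$.
Hence $h^0(X,\cO_X(\lfloor mE\rfloor+A))$ is bounded in $m$, and Theorem \ref{thm:chms} gives $E\equiv N_\sigma(E)$.

Suppose that $N_\sigma(E)$ has a component $\Gamma$.
Then $c(\Gamma)=0$.
Let $\Gamma'\equiv\Gamma$ be an effective $\R$-divisor.
For small $\epsilon>0$, the divisor $N_\sigma(E)+\epsilon(\Gamma'-\Gamma)$ is effective and numerically equivalent to $E$, so it is at least $N_\sigma(E)$.
Thus $\Gamma'\geq\Gamma$, and therefore $\Gamma'=\Gamma$.
Lemma \ref{lem:rigid} now gives $c(\Gamma)>0$, a contradiction.
Hence $E\equiv0$.
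\end{proof}

\begin{thm}\label{thm:cone}
Every big class in $N^1(X)$ is a positive linear combination of finitely many limit ramification classes.
\end{thm}

\begin{proof}
Let $x$ be a big class, and let $\Lambda'$ be the convex hull of $\Lambda$.
The set $\Lambda'$ is compact, and intersection with $H^{n-1}$ is positive on it.
So there is a largest real number $s$ such that $x-s\Lambda'$ meets $\Eff(X)$, and $s>0$.
By maximality, the compact convex set $x-s\Lambda'$ does not meet the big cone, which is the interior of $\Eff(X)$.
Hence there is a non-zero linear function $c$ which is non-negative on $\Eff(X)$ and non-positive on $x-s\Lambda'$.
Since $x$ is big, we have $c(w)\geq c(x)/s>0$ for all $w\in\Lambda'$.

Choose $w\in\Lambda'$ with $x-sw\in\Eff(X)$.
Then $c(x-sw)=0$, so $x=sw$ by Lemma \ref{lem:positive}.
\end{proof}

The pullbacks of different components of $R_f$ may grow at different rates.
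In the next proposition, we pull each of them back by its own iterate, so that they have comparable sizes.

\begin{prop}\label{prop:balanced}
There are constants $C_1,\delta>0$ with the following property.
For every sufficiently large integer $M$, there exist an integer $m>0$, a divisor $S_M$ and a $\Q$-divisor $G_M$ such that
\begin{itemize}
\item $0\leq G_M\leq S_M\leq R_{f^m}$,
\item $\|S_M\|\leq C_1M$, and
\item $G_M-\delta MH$ is ample.
\end{itemize}
\end{prop}

\begin{proof}
By Theorem \ref{thm:cone}, for small $\delta>0$ we can write $2\delta H=\sum_{i=1}^ra_iw_i$ with $w_i\in\Lambda$, $a_i>0$ and $\sum a_i<1$.
Let $D_i$ be a component of $R_f$ giving rise to $w_i$.
By Lemma \ref{lem:linear}(2), there is a constant $C_0$ such that, for every large $M$, we can find divisors $T_i=(f^{j_i})^*D_i$ with
\[
M\leq\|T_i\|\leq C_0M\qquad\text{and}\qquad\Bigl\|\frac{T_i}{\|T_i\|}-w_i\Bigr\|<\delta.
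\]
Let $S_M$ be the sum of the divisors $(f^j)^*D$, where $(D,j)$ runs through the distinct pairs among the $(D_i,j_i)$.
Then $\|S_M\|\leq rC_0M$, and \eqref{eq:chain} gives $S_M\leq R_{f^m}$ for $m>\max j_i$.
The $\R$-divisor
\[
G:=\sum_{i=1}^r\frac{a_iM}{\|T_i\|}\,T_i
\]
satisfies $0\leq G\leq S_M$ and $\|G-2\delta MH\|<\delta M$.
Hence $G-\delta MH$ is ample.
We obtain $G_M$ by decreasing the coefficients of $G$ slightly to rational numbers.
\end{proof}

\begin{cor}\label{cor:big}
Some $R_{f^m}$ supports an effective ample divisor, and $-K_X$ is big.
\end{cor}

\begin{proof}
The first assertion is contained in Proposition \ref{prop:balanced}.
Since $R_f\equiv K_X-f^*K_X$ and $P^j\to0$, we have $-K_X=\sum_{j\geq1}P^jR_f$ in $N^1(X)$.
All terms are pseudo-effective, and the sum of the first $m$ terms is the big class $P^mR_{f^m}$.
\end{proof}

\section{Decomposition of the trace map}

In this section, we convert Proposition \ref{prop:balanced} into a statement about the trace map.
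The ample divisor $G_M$ may have all its coefficients smaller than one, so Serre vanishing does not apply to it directly.
We pass to a blow-up on which a suitable integral divisor is ample.
This is a variant of the proof of Fujita's approximation theorem in \cite{DEL00}, with test ideals in place of multiplier ideals.

\begin{lem}\label{lem:division}
Let $u_0,\dots,u_N$ be sections of a line bundle $A$ on $X$ with no common zero.
Let $M$ run through an infinite set of positive integers.
For each $M$, let $S_M$ be a divisor and $E_M$ a $\Q$-divisor with $0\leq E_M\leq S_M$.
Assume that $S_M/M\to\lambda$ and $E_M/M\to\eta$ in $N^1(X)$, and that $\lambda-\eta$ is ample.
Then, for $M\gg0$, the canonical section $s_M$ of $\cO_X(S_M)$ can be written as
\[
s_M=\sum_{i=0}^Nu_it_i\qquad\text{with }t_i\in H^0(X,\cO_X(S_M)\otimes A^{-1}).
\]
\end{lem}

\begin{proof}
Choose a $\Q$-divisor $D$ whose class is close to $(\lambda+\eta)/2$, so that $D-\eta$ and $\lambda-D$ are ample.
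Then $D$ is big.
Put $H_0=K_X+(n+1)H$, and fix a positive integer $a$ such that $aD$ is integral and $\lambda-D-H_0/a$ is ample.
Let $\mathfrak b$ be the asymptotic test ideal of $aD$.
Let $\mu\colon Y\to X$ be the normalized blow-up of $\mathfrak b$, and write $\mathfrak b\cO_Y=\cO_Y(-Z)$.

By Theorem \ref{thm:mustata}(1), the divisor $\mu^*(aD+H_0)-Z$ is globally generated.
It is also $\mu$-ample.
Therefore
\begin{equation}\label{eq:ample}
\mu^*\lambda-\frac1aZ=\mu^*\Bigl(\lambda-D-\frac1aH_0\Bigr)+\frac1a\bigl(\mu^*(aD+H_0)-Z\bigr)
\end{equation}
is ample.

For $M\gg0$, the $\Q$-divisor $D-E_M/M$ is ample.
Hence, for sufficiently divisible $l$, the base ideal of $|laD|$ contains $\cO_X(-laE_M/M)$.
By Theorem \ref{thm:mustata}(2), we have $\cO_X(-laE_M/M)\subset\mathfrak b^l$, and so
\[
\mu^*S_M\geq\mu^*E_M\geq\frac MaZ.
\]
Thus $\mu^*s_M$ is a section of the subsheaf
\[
L_M:=\cO_Y(\mu^*S_M-\lfloor M/a\rfloor Z)\subset\mu^*\cO_X(S_M).
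\]

Let $\cK$ be the kernel of the surjection $(u_i)\colon(\mu^*A^{-1})^{\oplus(N+1)}\to\cO_Y$.
The classes $L_M/M$ converge to the ample class \eqref{eq:ample}.
By Fujita's vanishing theorem \cite{Fuj83}, we have $H^1(Y,\cK\otimes L_M)=0$ for $M\gg0$.
Hence $\mu^*s_M=\sum u_it_i$ with
\[
t_i\in H^0(Y,L_M\otimes\mu^*A^{-1})\subset H^0(X,\cO_X(S_M)\otimes A^{-1}).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:trace}
Let $f$ be a separable $\pi_1$-surjective int-amplified endomorphism of $X$.
Let $u_0,\dots,u_N$ be sections of a line bundle $A$ with no common zero.
Then there exist an iterate $g=f^m$ and $\cO_X$-linear maps $\tau_i\colon g_*A\to\cO_X$ such that
\[
\Tr_g(x)=\sum_{i=0}^N\tau_i(u_ix)
\]
for every local section $x$ of $g_*\cO_X$.
\end{thm}

\begin{proof}
Take $S_M$ and $G_M$ as in Proposition \ref{prop:balanced}, and put $E_M=S_M-G_M$.
The classes $S_M/M$ are bounded.
So are the classes $E_M/M$, because $0\leq E_M\leq S_M$.
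Along a subsequence, they converge to classes $\lambda$ and $\eta$.
The class $\lambda-\eta-\delta H$ is nef, so $\lambda-\eta$ is ample.

By Lemma \ref{lem:division}, we have $s_M=\sum u_it_i$ for some $M$.
Let $g=f^m$ be an iterate with $S_M\leq R_g$.
Then $J_g$ is a multiple of $s_M$, so $J_g=\sum u_iJ_i$ with $J_i\in H^0(X,\cO_X(R_g)\otimes A^{-1})$.
We let $\tau_i$ be the map corresponding to $J_i$ under \eqref{eq:duality}.
\end{proof}

\section{Proof of the main theorems}

In this section, we prove Theorems \ref{thm:regular} and \ref{thm:lift}.
We start with a standard consequence of Serre vanishing.

\begin{lem}\label{lem:twist}
There is a globally generated line bundle $A$ on $X$ such that, for every effective divisor $D$, the evaluation map
\[
\Hom(F^e_*\cO_X(D),A)\to H^0(X,A),\qquad\psi\mapsto\psi(1),
\]
is surjective for some $e>0$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the kernel of the surjective trace map $F_*\omega_X\to\omega_X$.
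Choose an ample line bundle $L$ such that $A:=\omega_X\otimes L$ is globally generated and $H^1(X,\mathcal B\otimes L^l)=0$ for all $l\geq1$.
Then the trace maps
\[
H^0(X,\omega_X\otimes L^{p^{b+1}})\to H^0(X,\omega_X\otimes L^{p^b})
\]
are surjective for all $b\geq0$.

Regular $F$-finite rings are strongly $F$-regular, so the trace map $F^a_*(\omega_X(-D))\to\omega_X$ is surjective for some $a>0$.
By Serre vanishing, it is surjective on global sections after tensoring with $L^{p^b}$ for $b\gg0$.
With $e=a+b$, the composite
\[
H^0(X,\omega_X(-D)\otimes L^{p^e})\to H^0(X,\omega_X\otimes L^{p^b})\to H^0(X,\omega_X\otimes L)
\]
is therefore surjective.
By duality for $F^e$, it is the evaluation map in the statement.
\end{proof}

\begin{thm}[Theorem \ref{thm:regular}]\label{thm:regular'}
Let $X$ be a smooth projective variety with an int-amplified endomorphism $f$ of degree $d$ prime to $p$.
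Then the following are equivalent.
\begin{enumerate}
\item $X$ is globally $F$-regular.
\item $\pi_1(X)$ is finite.
\item $f$ is $\pi_1$-surjective.
\item $\chi(X,\cO_X)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:gfr}, condition (1) implies the others.

We show that (3) implies (1).
Note that $f$ is separable.
Take $A$ as in Lemma \ref{lem:twist}, and let $u_0,\dots,u_N$ be a basis of $H^0(X,A)$.
Take $g=f^m$ and $\tau_i$ as in Theorem \ref{thm:trace}.
Let $D$ be an effective divisor.
Applying Lemma \ref{lem:twist} to $g^*D$, we find $e>0$ and maps $\psi_i\colon F^e_*\cO_X(g^*D)\to A$ with $\psi_i(1)=u_i$.
Since $F$ commutes with $g$, we can form the composite
\[
F^e_*\cO_X(D)\xrightarrow{\ g^*\ }g_*F^e_*\cO_X(g^*D)\xrightarrow{\ \sum\tau_i\circ g_*\psi_i\ }\cO_X.
\]
It sends $1$ to $\sum\tau_i(u_i)=\Tr_g(1)=d^m$, which is non-zero in $k$.
Hence $\cO_X\to F^e_*\cO_X(D)$ splits.

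Finally, assume (2) or (4).
After choosing a base point and a path to its image, $f$ induces an endomorphism $\phi$ of $\pi:=\pi_1(X)$, and $f^j$ induces $\phi^j$ up to conjugation.
The subgroups $\phi^j(\pi)$ are open and decreasing.
Let $X_j\to X$ be the corresponding connected \'etale covers, and let $d_j$ be their degrees.
The morphism $f^j$ factors through $X_j$.

We claim that the $d_j$ are bounded.
This is clear under (2).
The finite morphism $X\to X_j$ has degree prime to $p$, so the trace shows that $H^i(X_j,\cO_{X_j})$ is a direct summand of $H^i(X,\cO_X)$.
Therefore
\[
d_j\,|\chi(X,\cO_X)|=|\chi(X_j,\cO_{X_j})|\leq\sum_ih^i(X,\cO_X),
\]
which proves the claim under (4).

So $\phi^{j+1}(\pi)=\phi^j(\pi)$ for some $j$.
Then $f$ lifts to a $\pi_1$-surjective endomorphism of $X_j$.
The lift is int-amplified and has degree $d$.
By the implication already proved, $X_j$ is globally $F$-regular.
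Hence $1=\chi(X_j,\cO_{X_j})=d_j\,\chi(X,\cO_X)$, so $d_j=1$ and $X_j=X$.
\end{proof}

\begin{thm}[Theorem \ref{thm:lift}]\label{thm:lift'}
If the equivalent conditions of Theorem \ref{thm:regular'} hold, then $X$ is simply connected and $F$-liftable.
\end{thm}

\begin{proof}
By Proposition \ref{prop:gfr}, $X$ is simply connected.
Let $o\in\Ext^1(\Omega^1_X,B^1_X)$ be the class of \eqref{eq:cartier}.
We view it as a morphism $\Omega^1_X\to B^1_X[1]$ in the derived category.
By Theorem \ref{thm:ms}, it suffices to show that $o=0$.

Choose a globally generated line bundle $A$ with $\Ext^1(\Omega^1_X,B^1_X\otimes A)=0$, and a basis $u_0,\dots,u_N$ of $H^0(X,A)$.
Let $\beta_i\colon B^1_X\to B^1_X\otimes A$ be the map given by $u_i$.
Then
\begin{equation}\label{eq:killed}
\beta_i[1]\circ o=0\qquad\text{for all }i.
\end{equation}
The sections $u_i^p$ of $A^p$ have no common zero.
By Theorem \ref{thm:trace}, there are an iterate $g=f^m$ and maps $\tau_i\colon g_*A^p\to\cO_X$ such that $\Tr_g(x)=\sum\tau_i(u_i^px)$.
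Let $\Tr_B\colon g_*B^1_X\to B^1_X$ and $\Tr_\Omega\colon g_*\Omega^1_X\to\Omega^1_X$ be the trace maps of Lemma \ref{lem:forms}.

\begin{claim}\label{claim:factor}
There are $\cO_X$-linear maps $\gamma_i\colon g_*(B^1_X\otimes A)\to B^1_X$ such that $\Tr_B=\sum\gamma_i\circ g_*\beta_i$.
\end{claim}

\begin{claimproof}
Since $X$ is globally $F$-regular, the sequence \eqref{eq:frob} splits.
Let $s\colon B^1_X\to F_*\cO_X$ be an $\cO_X$-linear section of $\mathrm d$.
Tensoring with $A$, we get a map $s_A\colon B^1_X\otimes A\to F_*\cO_X\otimes A=F_*A^p$ with $s_A(\beta_i(\alpha))=u_i^p\,s(\alpha)$.
We define $\gamma_i$ as the composite
\[
g_*(B^1_X\otimes A)\xrightarrow{\ g_*s_A\ }g_*F_*A^p=F_*g_*A^p\xrightarrow{\ F_*\tau_i\ }F_*\cO_X\xrightarrow{\ \mathrm d\ }B^1_X.
\]
For a local section $\alpha$ of $g_*B^1_X$, we have
\[
\sum_i\gamma_i(\beta_i(\alpha))=\mathrm d\sum_i\tau_i(u_i^p\,s(\alpha))=\mathrm d\Tr_g(s(\alpha))=\Tr_B(\mathrm d\,s(\alpha))=\Tr_B(\alpha),
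\]
as required.
\end{claimproof}

The functor $g_*$ is exact, and the trace is a morphism of exact sequences by Lemma \ref{lem:forms}.
Hence Claim \ref{claim:factor} and \eqref{eq:killed} give
\[
o\circ\Tr_\Omega=\Tr_B[1]\circ g_*o=\sum_i\gamma_i[1]\circ g_*(\beta_i[1]\circ o)=0.
\]
Composing with the pullback map $\Omega^1_X\to g_*\Omega^1_X$, we obtain $d^mo=0$.
Since $d$ is prime to $p$, we conclude that $o=0$.
\end{proof}

\begin{cor}[Corollary \ref{cor:rcc}]\label{cor:rcc'}
Let $X$ be a rationally chain connected smooth projective variety with an int-amplified endomorphism of degree prime to $p$.
Then $X$ is globally $F$-regular, of Fano type, and $F$-liftable.
\end{cor}

\begin{proof}
By a theorem of Koll\'ar, a rationally chain connected smooth projective variety has finite \'etale fundamental group (see \cite{CL04}).
We apply Theorems \ref{thm:regular'} and \ref{thm:lift'} and Proposition \ref{prop:gfr}.
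\end{proof}

\begin{rmk}
Jovinelly, Lehmann and Riedl \cite{JLR26} recently showed that projective globally $F$-regular varieties are rationally chain connected.
By their result, rational chain connectedness can be added to the list in Theorem \ref{thm:regular'}.
Some hypothesis of this kind is needed in Theorem \ref{thm:lift'}: a supersingular elliptic curve has int-amplified endomorphisms of degree prime to $p$ and is not $F$-liftable.
\end{rmk}

We end with the application to the characterization of toric varieties.

\begin{cor}\label{cor:toric}
Assume Conjecture \ref{conj:awz} in dimension $n$.
Let $X$ be a rationally chain connected smooth projective variety of dimension $n$ over an algebraically closed field $k$ of any characteristic.
If $X$ has an int-amplified endomorphism $f$ whose degree is invertible in $k$, then $X$ is toric.
\end{cor}

\begin{proof}
In positive characteristic, this follows from Corollary \ref{cor:rcc'} and Proposition \ref{prop:gfr}.

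In characteristic zero, $X$ is simply connected.
We spread out $X$, $f$ and a very ample divisor $H$ with $f^*H-H$ ample over the spectrum $S$ of a finitely generated subring of $k$ in which $\deg f$ is invertible.
After shrinking $S$, the geometric fibers over closed points are smooth projective varieties with an int-amplified endomorphism of degree $\deg f$.
They are simply connected, since the specialization map on fundamental groups is surjective.
By Theorem \ref{thm:lift'} and Conjecture \ref{conj:awz}, they are toric.

The lattice polytopes of these polarized toric varieties all have volume $H^n/n!$, so there are finitely many of them up to lattice equivalence \cite{LZ91}.
Hence one polytope occurs over a dense set of closed points of $S$.
The scheme of polarized isomorphisms between our family and the toric scheme of this polytope is of finite type over $S$.
Its image is constructible and dense, so it contains the generic point of $S$.
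Therefore $X$ is toric.
\end{proof}

\end{document}
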